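\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Qq}{\mathbb{Q}}\newcommand{\Zz}{\mathbb{Z}}\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qp}{\mathbb{Q}_p}\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\mcA}{\mathcal{A}}\newcommand{\mcC}{\mathcal{C}}\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}\newcommand{\mcF}{\mathcal{F}}\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mfa}{\mathfrak{a}}\newcommand{\mfp}{\mathfrak{p}}\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\bfG}{\mathbf{G}}\newcommand{\bfK}{\mathbf{K}}\newcommand{\rmm}{\mathrm{m}}
\newcommand{\eps}{\varepsilon}\newcommand{\ov}{\overline}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
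\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Gal}{Gal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Trilinear periods and non-vanishing]{Trilinear Periods, $p$-adic Banach Representations
and Non-Vanishing of Triple Product Central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the central values $L(1/2,g\times h\times f)$, of degree eight over $\Qq$, when two
newforms $g,h$ of weight $2$ are fixed and the third has level $qp^m$ with $m\to\infty$. The
second moment of this family is out of reach of present analytic methods. Under local conditions
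on $g,h$ at $p$ and $q$, we prove that an explicit positive proportion of these values are
non-zero. For the levels $2\cdot 3^m$ and $2\cdot 5^m$ we prove the minimalist conjecture for the
family: with $O(p^{m/2})$ exceptions, the central value vanishes only when a root number forces it
to. The case $g=h$ is allowed and gives the same results for $L(1/2,\Sym^2g\times f)$. We produce
one non-zero trilinear period by evaluating a moment. We then use the $p$-adic Langlands
correspondence for $\GL_2(\Qp)$ to confine the vanishing periods to a closed subset of the
spectrum of a Hecke algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\bf Introduction}

In a natural family of self-dual $L$-functions, one expects that almost all members with root
number $+1$ do not vanish at $s=1/2$ (see \cite{KS}). This is often called the \emph{minimalist
conjecture}. The weaker assertion that a positive proportion do not vanish is already open for
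most families.

The usual approach compares a mollified first moment with a mollified second moment. For modular
forms $f$ of large level, after the work of Duke \cite{Duke}, it gave a positive proportion for
$L(1/2,f)$ (Iwaniec and Sarnak \cite{IS}) and for $L(1/2,g\times f)$ with $g$ fixed (Kowalski,
Michel and VanderKam \cite{KMV}). In the second example the family has about $Q$ members and the
conductors are about $Q^2$.

The next example is the triple product $L(s,g\times h\times f)$ with $g$ and $h$ fixed. The family
still has about $Q$ members, but the conductors are about $Q^4$, and only the first moment is
accessible. Such first moments have been studied a great deal. X.~Li \cite{Li} and, in the level
aspect, Khan \cite{Khan} treated the product of a $\GL_3\times\GL_2$ and a $\GL_2$ $L$-function,
which is the shape of the case $g=h$. Venkatesh \cite{Ven} and Hu \cite{Hu} obtained subconvex
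bounds for triple products in the level aspect. Blomer, Li and Miller \cite{BLM} treated
$\GL_4\times\GL_2$, and Nelson and Venkatesh \cite{NV} treated Gan--Gross--Prasad pairs with the
form on the larger group fixed. Combined with a bound for the individual values, a first moment
yields a small power of $Q$ non-vanishing members. To our knowledge, no positive proportion was
known in any level aspect for two fixed cusp forms $g,h$ without complex multiplication. In this
paper we obtain one for levels $qp^m$, and in two towers we obtain the full conjecture.

\subsection{Triple product $L$-functions with two fixed factors}

All newforms below have weight $2$ and trivial nebentypus. We write $a_n(f)$ for the Fourier
coefficients of $f$ and $w_p(f)\in\{\pm1\}$ for its Atkin--Lehner eigenvalue at $p$. All
$L$-functions are normalized to have centre $1/2$.

\subsubsection{The main assumptions}\label{assumptions}
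Let $p$ be an odd prime and $q\neq p$ a prime. We fix embeddings of $\ov\Qq$ into $\Cc$ and
$\ov\Qq_p$. Let $g,h$ be newforms of levels $N_g,N_h$. We assume the following.
\begin{itemize}
\item[--] The prime $q$ divides $N_g$ and $N_h$ exactly once. We set $\eps=a_q(g)a_q(h)\in\{\pm1\}$.
\item[--] The numbers $a_p(g)$ and $a_p(h)$ are $p$-adic units. Let $\alpha_g$ be the unit root of
$X^2-a_p(g)X+p$ if $p\nmid N_g$, let $\alpha_g=a_p(g)=\pm1$ if $p\mid N_g$, and define $\alpha_h$
likewise. We require
\begin{equation}\label{nu}
\nu:=\alpha_h/\alpha_g\in\{\pm1\}.
\end{equation}
\item[--] Either $g=h$, or $h$ is not a twist of $g$.
\end{itemize}
Condition \eqref{nu} is automatic if $g=h$, and also if $p$ divides both levels exactly once.

For $m\geq3$ let $\mcF_m$ be the set of newforms $f$ of level $qp^m$ with $a_q(f)=\eps$, and put
$$\mcF_m^{\pm}=\{f\in\mcF_m,\ \nu^mw_p(f)=\pm1\},\qquad
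\mcE_m=\begin{cases}\mcF_m&\text{if }g\neq h,\\ \mcF_m^+&\text{if }g=h.\end{cases}$$
We have $|\mcE_m|\asymp p^m$. The set $\mcE_m$ consists of the newforms of level $qp^m$ for which
no functional equation forces $L(1/2,g\times h\times f)$ to vanish. Indeed the root number of the
triple product is $\eps a_q(f)$ by \cite{Prasad}, while for $g=h$ one has
\begin{equation}\label{factor}
L(s,g\times g\times f)=L(s,\Sym^2g\times f)L(s,f)
\end{equation}
and $L(s,f)$ has root number $a_q(f)w_p(f)$.

\subsubsection{Density one and positive proportion}

\begin{thm}\label{thmA}
Let the notation and assumptions be as in \S\ref{assumptions}, with $q=2$ and $p\in\{3,5\}$. Then
$$|\{f\in\mcE_m,\ L(1/2,g\times h\times f)=0\}|\ll_{g,h}p^{m/2}.$$
In particular the proportion of $f\in\mcE_m$ with $L(1/2,g\times h\times f)\neq0$ tends to $1$.
\end{thm}

This applies for instance to the elliptic curves of conductors $30$ and $42$, with $p=3$. For
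general $p$ and $q$ we define the positive integer
\begin{equation}\label{kappa}
\kappa=\frac{(q-1)(p^2-1)}{24}\ \text{ if }p\geq5,\qquad \kappa=q-1\ \text{ if }p=3.
\end{equation}

\begin{thm}\label{thmB}
Let the notation and assumptions be as in \S\ref{assumptions}. Then
$$\liminf_{m\to\infty}\frac{|\{f\in\mcE_m,\ L(1/2,g\times h\times f)\neq0\}|}{|\mcE_m|}
\geq\frac1\kappa .$$
\end{thm}

The two cases of Theorem \ref{thmA} are those in which $\kappa=1$. Since sets of density one may
be intersected, Theorem \ref{thmA} and \eqref{factor} also give simultaneous non-vanishing for
any number of $L$-functions of degree six.

\begin{cor}
Let $p\in\{3,5\}$. Let $E_1,\dots,E_n$ be elliptic curves over $\Qq$ with multiplicative
reduction at $2$ and with ordinary or multiplicative reduction at $p$. For all but $O(p^{m/2})$
of the newforms $f$ of level $2p^m$ with $a_2(f)=1$ and root number $+1$, we have
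$$L(1/2,\Sym^2E_1\times f)\cdots L(1/2,\Sym^2E_n\times f)\neq0.$$
\end{cor}

\subsection{$L$-functions and trilinear periods}

\subsubsection{From periods to $L$-functions}
Let $\bfG$ be the projective group of the definite quaternion algebra of discriminant $q$. Each
$f\in\mcF_m$ corresponds to a new vector $F_f$ on the adelic quotient $[\bfG]$. In
\S\ref{secmoment} we choose a function $\Phi_m$, which is a finite sum of products of a form
attached to $g$ by a form attached to $h$, and we set
$$\mcP(f)=\int_{[\bfG]}F_f\,\Phi_m .$$
By Jacquet's conjecture, proved by Harris and Kudla \cite{HK},
\begin{equation}\label{HK}
\mcP(f)\neq0\ \Longrightarrow\ L(1/2,g\times h\times f)\neq0 .
\end{equation}

\begin{prop}\label{propmoment}
Let $s$ be either sign if $g\neq h$, and let $s=+$ if $g=h$. As $m\to\infty$, the sum
$\sum_{f\in\mcF_m^s}|\mcP(f)|^2/\|F_f\|^2$ tends to a positive limit.
\end{prop}

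\subsubsection{From one period to almost all}
We use Proposition \ref{propmoment} only to find one non-zero period of each relevant sign. In
\S\ref{sechecke} we define a commutative noetherian $p$-adic Hecke algebra $A$, independent of
$m$. Each $f\in\mcF_m$ gives a prime ideal $\mfp_f$ of $A$. The main step of the paper is the
following.

\begin{thm}\label{thmC}
Let $s$ be a sign, let $m_0\geq3$ be odd, and let $f_0\in\mcF^s_{m_0}$ satisfy $\mcP(f_0)\neq0$.
There exists $c\in A-\mfp_{f_0}$ such that, for every $m\geq3$ and every $f\in\mcF_m^s$,
$$\mcP(f)=0\ \Longrightarrow\ c\in\mfp_f .$$
\end{thm}

We show in addition that each irreducible component of $\Spec A$ carries a proportion at least
$1/\kappa$ of the newforms, and that a proper closed subset of a component carries $O(p^{m/2})$ of
them.

\begin{remark}
When $\kappa>1$ we do not prove the minimalist conjecture. It would follow if every component of
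$\Spec A$ contained a form $f_0$ as in Theorem \ref{thmC}, for each relevant sign. We can exhibit
only one such component. The method also needs \eqref{nu}, and it says nothing about prime levels.
\end{remark}

\subsection{Relations to other works}

The proof of Proposition \ref{propmoment} by decay of matrix coefficients is the argument of
Venkatesh \cite{Ven}. That one non-zero value implies almost all is a familiar principle in
abelian towers, where a $p$-adic $L$-function has finitely many zeros; compare \cite{Vatsal}.
Trilinear periods on definite quaternion algebras were interpolated by Greenberg and Seveso
\cite{GS} and by Hsieh \cite{Hsieh} along families of finite slope. Our forms $f$ have infinite
slope. Loeffler \cite{Loeffler} constructed $p$-adic $L$-functions over universal deformation
spaces under a Panchishkin condition, which fails here.

What replaces that condition is a splitting of a module of rank two according to the local root
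number. On the Galois side this splitting is the \emph{local sign decomposition} of Burungale,
Kobayashi, Nakamura and Ota \cite{BKNO}. We do not use their theorem, but \S\ref{sectorus} is an
automorphic counterpart of it. The link between torus-invariant functionals on completed
cohomology and Galois cohomology comes from the work of Colmez \cite{Colmez}; see also \cite{CW}.
The counting of automorphic forms by ranks of Iwasawa modules follows Calegari and Emerton
\cite{CE}. Finally, in degree two and level one, Jin \cite{Jin} and Xue \cite{Xue} have recently
used congruences modulo $2$ to prove non-vanishing of central values.

\subsection{Idea of the Proofs and Structure of the Paper}

After fixing notation in \S\ref{secnot}, we prove Proposition \ref{propmoment} in
\S\ref{secmoment}. Because $g$ and $h$ are ordinary, the periods of all levels are, up to non-zero
constants, the values of a single $p$-adic measure $e$. It lies in the module $M$ of measures that
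transform under the diagonal torus of $\PGL_2(\Qp)$ by the unramified character defined by $\nu$
(\S\ref{secmeasure}). Since $\nu^2=1$, the Weyl element splits $M$ as $M^+\oplus M^-$. A newform
of sign $s$ defines a non-zero linear form on $M^s$.

In \S\ref{seccount} and \S\ref{sechecke} we count the newforms on closed subsets of $\Spec A$. In
particular both signs are Zariski dense in every component. In \S\ref{sectorus} we show that $M$
is finitely generated over $A$, and that its fibre at a supercuspidal point embeds in a local
Galois cohomology group of dimension $2$. The fibres of $M^+$ and $M^-$ there are therefore lines.
So a non-zero period at one such point means that the part of $e$ of sign $s$ generates $M^s$ on
a Zariski neighbourhood, and no period of sign $s$ vanishes on that neighbourhood. We conclude in
\S\ref{secend}.

\section{\bf Notations}\label{secnot}

\subsection{The group at $p$}
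Let $G=\PGL_2(\Qp)$ and $K=\PGL_2(\Zp)$, and let $K(n)$ be the principal congruence subgroup of
level $p^n$. We put
$$t=\begin{pmatrix}p&\\&1\end{pmatrix},\quad w=\begin{pmatrix}&1\\1&\end{pmatrix},\quad
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad \ov n(x)=wn(x)w .$$
Let $T$ be the diagonal torus and $T_0=T\cap K\simeq\Zp^\times$, with topological generator
$\gamma$. For integers $i,j$ with $i+j\geq1$, the group
$$K_{i,j}=n(p^i\Zp)\,T_0\,\ov n(p^j\Zp)$$
is conjugate to the Hecke congruence subgroup of level $p^{i+j}$. We have
$$tw=wt^{-1},\qquad tK_{i,j}t^{-1}=K_{i+1,j-1},\qquad wK_{i,j}w=K_{j,i}.$$
For $(i,j)=(\lfloor m/2\rfloor,\lceil m/2\rceil)$ we write $K_m=K_{i,j}$ and $W_m=t^{i-j}w$. The
element $W_m$ is the Atkin--Lehner involution of $K_m$.

Let $P$ be the pro-$p$ Sylow subgroup of $K_{0,1}$ if $p\geq5$, and let $P=K(1)$ if $p=3$. This is
a pro-$p$ group without torsion. (For $p\geq 5$ the group $G$ has no element of order $p$.)

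\subsection{Coefficients}
Let $L\subset\ov\Qq_p$ be a large enough finite extension of $\Qp$, with ring of integers $\mcO$
and residue field $k$. We write $(\cdot)^\vee$ for the Pontryagin dual, with values in $L/\mcO$.
The Iwasawa algebra $\Lambda=\mcO[[P]]$ is a noetherian domain, so finitely generated
$\Lambda$-modules have a rank, which is additive in exact sequences.

A smooth representation $\mcD$ of $G$ on a torsion $\mcO$-module is \emph{admissible} if
$\mcD^\vee$ is finitely generated over $\Lambda$. We then write $\rk\mcD$ for the rank of
$\mcD^\vee$, and
$$\Pi(\mcD)=\Hom^{\rm cont}_\mcO(\mcD^\vee,L)$$
for the associated admissible unitary Banach representation. Its dual is $\mcD^\vee[1/p]$.

\subsection{Automorphic forms}\label{secforms}
Let $[\bfG]=\bfG(\Qq)\backslash\bfG(\mathbb A_{\rm fin})$, with its invariant probability measure.
We identify $\bfG(\Qq_\ell)$ with $\PGL_2(\Qq_\ell)$ for $\ell\neq q$ and put
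$$K^p=\bfG(\Qq_q)\times\prod_{\ell\neq p,q}\PGL_2(\Zz_\ell).$$
We regard $\eps$ as the character $u\mapsto\eps^{v_q(\mathrm{nrd}\,u_q)}$ of this compact group.
Let $\mcA(R)$ be the space of continuous $R$-valued functions on $[\bfG]$ that transform under
$K^p$ by $\eps$. The group $G$ acts on it by right translation, and the Hecke operators $T_\ell$,
$\ell\neq p,q$, act as well. We set
$$\mcC=\mcA(L/\mcO),\qquad \mcH=\mcC^\vee,\qquad \Pi=\Pi(\mcC)=\mcA(L).$$

The stabilizer in $PK^p$ of a point of $[\bfG]$ is finite and embeds in $P$, so it is trivial. By
Eichler's mass formula the number of orbits of $PK^p$ is $[K:P](q-1)/24=\kappa$. Hence
\begin{equation}\label{free}
\mcH\simeq\Lambda^\kappa .
\end{equation}

By the Jacquet--Langlands correspondence, the space of smooth vectors of $\Pi\otimes\ov\Qq_p$ is
the direct sum of finitely many characters and of irreducible representations $\pi_f$. There is one
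$\pi_f$ for each newform $f$ of level $qp^n$, $n\geq0$, with $a_q(f)=\eps$. The $T_\ell$
distinguish these summands. By \cite{Cas1}, the space $\pi_f^{K_m}$ is zero for $m<n$ and has
dimension $m-n+1$ for $m\geq n$. In the latter case the trace of $W_m$ on it is $w_p(f)$ if $m-n$
is even, and $0$ otherwise.

For $f\in\mcF_m$ we choose a generator $F_f$ of $\pi_f^{K_m}$ whose values are real algebraic
integers. If $m$ is odd, then $\pi_f$ is supercuspidal, since the other representations of $G$
have conductor exponent even or equal to $1$.

\section{\bf The Test Vectors and the Moment of the Periods}\label{secmoment}

\subsection{Choice of the test vectors}
Let $\sigma_g=\sigma_{g,p}\otimes\sigma_g^p$ and $\sigma_h=\sigma_{h,p}\otimes\sigma_h^p$ be the
transfers of $g$ and $h$ to $\bfG$, realized in $\ov\Qq$-valued functions on $[\bfG]$.

We first choose a non-zero tensor $\xi=\sum_a\xi_a\otimes\xi'_a\in\sigma_g^p\otimes\sigma_h^p$
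that transforms under the diagonal action of $K^p$ by $\eps$, and is symmetric if $g=h$. At $q$
both representations are characters, with product $\eps$. At $\ell\nmid pN_gN_h$ we take spherical
vectors. At any other prime $\ell\neq p$ and for $n$ large, both local representations contain the
irreducible representation of $\PGL_2(\Zz_\ell)$ on the functions on $\mathbb P^1(\Zz/\ell^n)$
modulo the functions on $\mathbb P^1(\Zz/\ell^{n-1})$ (see \cite{Cas2}). This representation is
defined over $\Qq$, so its tensor square has a non-zero symmetric invariant vector, which we take.

At $p$, let $\phi_g\in\sigma_{g,p}$ be a non-zero vector fixed by $K_{0,1}$ such that
\begin{equation}\label{Up}
\sum_{x\bmod p}n(x)t\,\phi_g=\alpha_g\phi_g ,
\end{equation}
and choose $\phi_h$ likewise, with $\phi_h=\phi_g$ if $g=h$. For $i+j\geq1$ we define
$$\Phi_{i,j}=\sum_a(t^i\phi_g\otimes\xi_a)\cdot(wt^j\phi_h\otimes\xi_a'),$$
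where the dot is the pointwise product of functions on $[\bfG]$. We put
$\Phi_m=\Phi_{\lfloor m/2\rfloor,\lceil m/2\rceil}$. The factors are translates of finitely many
functions, each with finitely many values. After scaling $\xi$, all the $\Phi_{i,j}$ therefore lie
in $\mcA(\mcO)$.

\begin{lemma}\label{relations}
Let $i+j\geq 1$. The function $\Phi_{i,j}$ is fixed by $K_{i,j}$, and
$t\Phi_{i,j}=\Phi_{i+1,j-1}$. The averages of $\Phi_{i+1,j}$ and $\Phi_{i,j+1}$ over $K_{i,j}$ are
$(\alpha_g/p)\Phi_{i,j}$ and $(\alpha_h/p)\Phi_{i,j}$ respectively.
\end{lemma}

\begin{proof}
The vector $t^i\phi_g$ is fixed by $K_{i,1-i}$ and $wt^j\phi_h$ is fixed by $K_{1-j,j}$. Both
groups contain $K_{i,j}$. The second assertion follows from $tw=wt^{-1}$. The elements $n(p^ix)$,
$x\bmod p$, represent $K_{i,j}/K_{i+1,j}$. They fix $wt^j\phi_h$ and satisfy
$n(p^ix)t^{i+1}=t^in(x)t$, so \eqref{Up} gives the first average. The second is obtained in the
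same way from the $\ov n(p^jx)$.
\end{proof}

\subsection{Proof of Proposition \ref{propmoment}}
Let $K_m=K_{i,j}$ with $m\geq3$, and put
$$\Psi=\Phi_{i,j}-\frac{\alpha_g}p\Phi_{i-1,j}-\frac{\alpha_h}p\Phi_{i,j-1}
+\frac{\alpha_g\alpha_h}{p^2}\Phi_{i-1,j-1}.$$
By Lemma \ref{relations}, the averages of $\Psi$ over $K_{i-1,j}$ and $K_{i,j-1}$ vanish, and
$\Phi_m-\Psi$ is a sum of vectors fixed by one of these two groups. So $\Psi$ is the orthogonal
projection of $\Phi_m$ to the span of the $F_f$, $f\in\mcF_m$. By Parseval's identity,
\begin{equation}\label{parseval}
\sum_{f\in\mcF_m^\pm}\frac{|\mcP(f)|^2}{\|F_f\|^2}
=\frac12\big(\langle\Psi,\Psi\rangle\pm\nu^m\langle W_m\Psi,\Psi\rangle\big).
\end{equation}

Let $u_a=(t-\alpha_g/p)\phi_g\otimes\xi_a$ and $v_a=(t-\alpha_h/p)\phi_h\otimes\xi'_a$. These
functions do not depend on $m$. Moreover $\sum_au_a\otimes v_a\neq0$, because $t$ has no
eigenvector in an irreducible smooth representation of infinite dimension. Put $y=wt^{m-2}$. Then
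$y^2=1$ and $t^{1-i}W_mt^{i-1}=y$, so
$$t^{1-i}\Psi=\sum_au_a\cdot yv_a,\qquad t^{1-i}W_m\Psi=\sum_a v_a\cdot yu_a .$$
Consequently
$$\langle\Psi,\Psi\rangle=\sum_{a,b}\int u_a\ov u_b\cdot y(v_a\ov v_b),\qquad
\langle W_m\Psi,\Psi\rangle=\sum_{a,b}\int v_a\ov u_b\cdot y(u_a\ov v_b).$$

A locally constant function on $[\bfG]$ lies in a finite sum of automorphic representations. Those
which are not characters have infinite-dimensional component at $p$, and their matrix coefficients
tend to $0$ at infinity on $G$. As $m\to\infty$, only the projections of $u_a\ov u_b$ and
$v_a\ov u_b$ to characters therefore contribute.

Since $g$ is Steinberg at $q$, it has no non-trivial self-twist. So the trivial character is the
only one that can occur in $u_a\ov u_b$, and
$$\langle\Psi,\Psi\rangle\longrightarrow\sum_{a,b}\langle u_a,u_b\rangle\langle v_a,v_b\rangle
=\Big\|\sum_au_a\otimes v_a\Big\|^2>0 .$$
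If $h$ is not a twist of $g$, no character occurs in $v_a\ov u_b$, and
$\langle W_m\Psi,\Psi\rangle\to0$. If $g=h$, then $\nu=1$, and $W_m\Psi=\Psi$ because $\xi$ is
symmetric. The proposition now follows from \eqref{parseval}. \qed

\section{\bf The Period as a $p$-adic Measure}\label{secmeasure}

Let $S$ be the module of locally constant $T_0$-invariant elements of $\mcA(\mcO)$. Each of them
is fixed by some $K_{i,j}$. We define
$$M=\{\mu\in\Hom_\mcO(S,\mcO),\ \mu(tF)=\nu\mu(F)\text{ for all }F\in S\}.$$
Since $p$ is odd we have $\mcC^{T_0}=S\otimes L/\mcO$, so that
\begin{equation}\label{Mdual}
M=\big(\mcC^{T_0}/(t-\nu)\mcC^{T_0}\big)^\vee .
\end{equation}
As $tw=wt^{-1}$ and $\nu=\nu^{-1}$, the involution $w$ acts on $M$. Let $M=M^+\oplus M^-$ be the
decomposition into eigenspaces. For $f\in\mcF_m$ we have the linear form
$$\lambda_f:M\to\ov\Qq_p,\qquad\lambda_f(\mu)=\mu(F_f).$$

\begin{prop}\label{propmeasure}
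There exists $e\in M$ such that, for all $m\geq3$ and $f\in\mcF_m$, the number $\lambda_f(e)$ is a
non-zero multiple of $\mcP(f)$.
\end{prop}

\begin{proof}
For $F\in S$ fixed by $K_{i,j}$ put
$$e(F)=\kappa\Big(\frac p{\alpha_g}\Big)^i\Big(\frac p{\alpha_h}\Big)^j\int_{[\bfG]}F\,\Phi_{i,j}.$$
By Lemma \ref{relations} this does not change when $i$ or $j$ increases, so it is well defined.
Take $i,j\geq1$. The integrand has values in $\mcO$ and is invariant under $(K_{i,j}\cap P)K^p$.
The index $[P:K_{i,j}\cap P]$ divides $p^{i+j}$, and $PK^p$ acts freely with $\kappa$ orbits. As
$\alpha_g$ and $\alpha_h$ are units, $e(F)\in\mcO$. Finally $t\Phi_{i,j}=\Phi_{i+1,j-1}$ gives
$e(tF)=(\alpha_h/\alpha_g)e(F)=\nu e(F)$.
\end{proof}

\begin{prop}\label{propsurvive}
Let $m\geq 3$ and $f\in\mcF_m^s$. Then $\lambda_f$ vanishes on $M^{-s}$ and is non-zero on $M^s$.
\end{prop}

\begin{proof}
Write $F=F_f$ and $K_m=K_{i,j}$. For $\mu\in M^\pm$ we have
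$$w_p(f)\mu(F)=\mu(t^{i-j}wF)=\pm\nu^m\mu(F),$$
which proves the first assertion.

For the second we may enlarge $L$ so that $F\in S$. Suppose that $\lambda_f=0$, and let $n\geq1$.
By \eqref{Mdual}, the image $F'$ of $p^{-n}F$ in $\mcC$ equals $(t-\nu)u$ for some
$u\in\mcC^{T_0}$. For every $r\geq1$ we get
$$u=\nu^rt^ru-\sum_{a=0}^{r-1}\nu^{a+1}t^aF'
=\nu^rt^{-r}u+\sum_{a=1}^{r}\nu^{a+1}t^{-a}F'.$$
The group $\ov n(p^j\Zp)$ fixes $t^aF'$ for $a\geq0$. It also fixes $t^ru$ for $r$ large, since
$u$ is smooth. So it fixes $u$. The second expression shows in the same way that $n(p^{i-1}\Zp)$
fixes $u$. Thus $u$ is fixed by $K_{i-1,j}$.

Lift $u$ to $\tilde u\in S[1/p]$, fixed by $K_{i-1,j}$. Then $t\tilde u$ is fixed by $K_{i,j-1}$,
and
$$F-p^n(t-\nu)\tilde u\in p^nS^{K_m}.$$
Since $F$ is new, $\int F\tilde u=\int F\,t\tilde u=0$. Hence $\int F^2$ lies in $p^n$ times the
finitely generated $\mcO$-module $\{\int FF'',\ F''\in S^{K_m}\}$. This holds for every $n$, so
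$\int F^2=0$. This is impossible, as $F$ is real and non-zero.
\end{proof}

\section{\bf Counting Newforms in Subrepresentations}\label{seccount}

Let $\mcD\subset\mcC$ be a subrepresentation stable under the $T_\ell$. Then $\Pi(\mcD)$ is a
closed subspace of $\Pi$, and its smooth vectors are a sum of some of the summands described in
\S\ref{secforms}. Let $\mcF_m^\pm(\mcD)$ be the set of $f\in\mcF_m^\pm$ for which $\pi_f$ occurs.

\begin{prop}\label{propcount}
As $m\to\infty$ we have $|\mcF_m^\pm|\asymp p^m$ and
\begin{equation}\label{density}
|\mcF_m^\pm(\mcD)|=\Big(\frac{\rk\mcD}{\kappa}+o(1)\Big)|\mcF_m^\pm| .
\end{equation}
If $\rk\mcD=0$, then $|\mcF_m^\pm(\mcD)|\ll_{\mcD}p^{m/2}$.
\end{prop}

In this section only, we regard modules as $\Zp[[P]]$-modules and write
$Q^*=\Hom^{\rm cont}(Q,\Qp)$. This multiplies all ranks and dimensions by $[L:\Qp]$. We use two
known results.
\begin{itemize}
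\item[--] If $Q$ is a finitely generated $\Zp[[P]]$-module of rank $0$, then (\cite{Harris}; see
also \cite{BLLS})
\begin{equation}\label{harris}
\dim(Q^*)^{K(n)}\ll_Qp^{2n}.
\end{equation}
\item[--] If a compact $p$-adic analytic group $\bfK$ has no non-trivial finite normal subgroup,
then the noetherian ring $\Zp[[\bfK]]$ is prime \cite{AB}.
\end{itemize}

\subsection{Modules of rank zero}

\begin{lemma}\label{torsion}
Let $Q$ be as in \eqref{harris} and let $T_1=T\cap K(1)$. Then
$\dim(Q^*)^{T_1K(n)}=o(p^{2n})$.
\end{lemma}

\begin{proof}
We extend scalars to $\ov\Qq_p$. For $n\geq 2$, let $V_n$ be the $K(1)$-stable complement of
$(Q^*)^{K(n-1)}$ in $(Q^*)^{K(n)}$. By \eqref{harris}, it is enough to show that
$\dim V_n^{T_1}\leq\eta_n\dim V_n$ with $\eta_n\to0$.

Put $r=\lfloor n/2\rfloor$. The group $K(n-r)/K(n)$ is isomorphic to $\mathfrak{sl}_2(\Zz/p^r)$.
By means of the trace form, its characters are indexed by $X\in\mathfrak{sl}_2(\Zz/p^r)$. Those
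which occur in $V_n$ have $X\not\equiv0\bmod p$, and their multiplicities are constant on the
orbits of $K(1)$. A vector fixed by $T_1$ involves only those $X$ with $\tr(HX)\equiv0\bmod p^r$,
where $H=\diag(1,-1)$. So we may take for $\eta_n$ the supremum, over the primitive
$X\in\mathfrak{sl}_2(\Zp)$, of the Haar probability of the set
$$\{u\in K(1),\ \tr(HuXu^{-1})\equiv0\bmod p^r\}.$$
This probability is continuous in $X$. It decreases to $0$ as $r\to\infty$, because
$u\mapsto\tr(HuXu^{-1})$ is a non-zero regular function on $\PGL_2$, whose zero set has measure
$0$. By Dini's theorem the convergence is uniform.
\end{proof}

\subsection{Proof of Proposition \ref{propcount}}
Let $\bfK=K$ if $m$ is even, and let $\bfK$ be the normalizer of $K_{0,1}$ if $m$ is odd. This
group contains $P$, $K_m$ and $W_m$. A finite normal subgroup of $\bfK$ centralizes an open
subgroup, so it is trivial. Hence $R=\Zp[[\bfK]]$ is prime.

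For a finitely generated $R$-module $Q$, let $d^\pm_m(Q)$ be the dimension of the
$\pm1$-eigenspace of $W_m$ on $(Q^*)^{K_m}$, and let $\rho(Q)$ be the rank of $Q$ over
$\Zp[[P]]$. We claim that
\begin{equation}\label{dm}
d_m^\pm(Q)=\big(\rho(Q)+o(1)\big)\frac{(p+1)p^{m-1}}{2[K:P]} .
\end{equation}
For $Q=R$ this is an index computation. If $\rho(Q)=0$ it follows from Lemma \ref{torsion}, since
$K_m\supset T_1K(\lceil m/2\rceil)$.

In general, the ring of fractions of $R$ is simple artinian by Goldie's theorem. It is obtained by
inverting the non-zero elements of the Iwasawa algebra of an open normal uniform subgroup. So there
are $a\geq0$ and $b\geq1$ such that $Q^b$ and $R^a$ become isomorphic over it. Clearing
denominators gives maps $R^a\to Q^b$ and $Q^b\to R^a$ whose cokernels have rank $0$. For any map
$Q_1\to Q_2$ with cokernel $Q_3$ we have $d_m^\pm(Q_2)\leq d_m^\pm(Q_1)+d_m^\pm(Q_3)$. Thus
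$b\,d_m^\pm(Q)=a\,d_m^\pm(R)+o(p^m)$, which is \eqref{dm}.

Now take $Q=\mcD^\vee$. Let $D_m$ be the dimension of $\Pi(\mcD)^{K_m}$ over $L$, and let $\tau_m$
be the trace of $W_m$ on this space. By \S\ref{secforms},
\begin{align*}
|\mcF_m^+(\mcD)|+|\mcF_m^-(\mcD)|&=D_m-2D_{m-1}+D_{m-2}+O(1),\\
|\mcF_m^+(\mcD)|-|\mcF_m^-(\mcD)|&=\nu^m(\tau_m-\tau_{m-2})+O(1).
\end{align*}
With \eqref{dm} this gives
$$|\mcF_m^\pm(\mcD)|=\big(\rk\mcD+o(1)\big)\frac{(p+1)(p-1)^2p^{m-3}}{2[K:P]}.$$
Comparing with the case $\mcD=\mcC$ and using \eqref{free}, we obtain \eqref{density}.

Finally let $f\in\mcF_m$ and $j=\lceil m/2\rceil$. The vector $F_f$ is fixed by $K(j)$ but not by
$\ov n(p^{j-1}\Zp)$. So a primitive character of $\ov n(\Zp)/\ov n(p^j\Zp)$ occurs in
$\pi_f^{K(j)}$. Conjugating by $T_0$, we see that all primitive characters occur, so that
$\dim\pi_f^{K(j)}\geq(p-1)p^{j-1}$. If $\rk\mcD=0$, then \eqref{harris} shows that
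$|\mcF_m^\pm(\mcD)|\ll p^j$. \qed

\section{\bf The Hecke Algebra and its Components}\label{sechecke}

\subsection{Recollections on representations of $\GL_2(\Qp)$}\label{secLL}
We need the following results.

\smallskip
\noindent(L1) \emph{Finiteness} (\cite{Pas} for $p\geq5$; \cite[Theorem 1.1, Corollary 1.5]{PT}
for all $p$). Admissible representations of $G$ on torsion $\mcO$-modules are locally finite
\cite[Theorem 2.3.8]{Em}, and the category of locally finite representations is a product of
blocks. After enlarging $L$, a given block has finitely many irreducible objects, all absolutely
irreducible. Its centre is a complete noetherian local $\mcO$-algebra with residue field $k$. The
endomorphism ring of the sum of the injective envelopes of its irreducible objects is finite over
the centre.

\smallskip
As $\mcC$ is admissible, its socle has finite length. So $\mcC$ lies in finitely many blocks. From
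now on all representations belong to these blocks. Let $Z$ be the product of their centres, and let
$J$ be the sum of the injective envelopes of their irreducible objects. The contravariant functor
$$\rmm(\mcD)=\Hom_G(\mcD,J)$$
is exact and faithful, and the $\mcO$-length of $\rmm(\mcD)$ is the length of $\mcD$. An admissible
$\mcD$ embeds in some $J^n$, so $\rmm(\mcD)$ is then finitely generated over $Z$.

An absolutely irreducible admissible unitary Banach representation is called \emph{ordinary} if it
is a subquotient of the parabolic induction of a unitary character. Such a representation is a
character, a principal series or a twist of the continuous Steinberg representation. It contains
no smooth supercuspidal representation.

\smallskip
\noindent(L2) \emph{Non-ordinary points of the centre} (\cite{Pas} for $p\geq5$;
\cite[\S1 and \S6]{PT} for all $p$). Let $\Pi_0$ be absolutely irreducible and non-ordinary. Every
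admissible unitary Banach representation on which $Z$ acts by the same character as on $\Pi_0$ is
a finite direct sum of copies of $\Pi_0$. (In those references, $Z[1/p]$ is the generic fibre of a
product of pseudo-deformation rings, and the character is the trace of an absolutely irreducible
Galois representation. The representations of finite length supported there correspond to the
modules of finite length over its deformation ring with fixed determinant, which is the completed
local ring of $Z[1/p]$.)

\smallskip
\noindent(L3) \emph{Restriction to the Borel subgroup} (\cite{Berger} in characteristic $p$;
\cite{Colmez,CD} and \cite[Theorem 1.1]{CDP} in characteristic $0$). Let $\sigma$ be an absolutely
irreducible supersingular representation over $k$, or an absolutely irreducible non-ordinary
Banach representation over $L$. There is an absolutely irreducible two-dimensional representation
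$V$ of $\Gal(\ov\Qq_p/\Qp)$, over $k$ or $L$ respectively, with the following property. Let $D$ be
the $(\varphi,\Gamma)$-module of $V$, or of a lattice in $V$. Then the dual of $\sigma$ is
$\varprojlim_\psi D^\sharp$, with $p$ inverted in the second case. The element $t^{-1}$ acts by
$\psi$, and $T_0$ acts through $\Gamma\simeq\Zp^\times$.

\subsection{The algebra $A$}
Let $A\subset\End_G(\mcC)$ be the algebra generated by the image of $Z$ and the $T_\ell$. It is
commutative. It embeds in $\End_Z(\rmm(\mcC))$, so it is finite over $Z$. Hence $A$ is a complete
noetherian semi-local ring, and its radical $\mfm$ has finite index. It acts on $\mcH$, $\Pi$, $S$
and $M^\pm$.

Since $A$ commutes with $G$ and the $T_\ell$, it acts on each $\pi_f$ by a character
$x_f:A\to\ov\Qq_p$. Let $\mfp_f$ be the kernel of $x_f$. The ring $A/\mfp_f$ is finite over $\mcO$;
let $L_f$ be its field of fractions. We have
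\begin{equation}\label{linear}
\lambda_f(c\mu)=x_f(c)\lambda_f(\mu)\qquad(c\in A,\ \mu\in M).
\end{equation}
For an ideal $I$ of $A$, let $\mcC[I]$ be the subrepresentation killed by $I$. Its dual is
$\mcH/I\mcH$, and $\mcF_m^\pm(\mcC[I])$ is the set of $f\in\mcF_m^\pm$ with $I\subset\mfp_f$.

\begin{lemma}\label{irreducible}
Let $f\in\mcF_m$ with $m\geq 3$ odd. Then $\Pi[\mfp_f]$, regarded as a representation over $L_f$,
is absolutely irreducible and non-ordinary.
\end{lemma}

\begin{proof}
The module $\rmm(\mcC[\mfp_f])=\rmm(\mcC)/\mfp_f$ is finitely generated over $\mcO$, so
$\Pi[\mfp_f]$ has finite length. After a finite extension of $L_f$, its irreducible subquotients
are absolutely irreducible \cite[\S1.2]{CDP}. Its space of smooth vectors is $\pi_f$, which is
irreducible and supercuspidal. So one of the subquotients, say $\Pi_0$, contains $\pi_f$, and is
therefore non-ordinary. By (L2) our representation is $\Pi_0^n$. As $\pi_f$ occurs once, $n=1$.
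\end{proof}

\subsection{The components of $\Spec A$}

\begin{prop}\label{propcomp}
\leavevmode
\begin{enumerate}
\item If $\mfa$ is a minimal prime of $A$, then $\rk\mcC[\mfa]\geq1$.
\item If an ideal $I$ is contained in no minimal prime, then $\rk\mcC[I]=0$.
\item The sum of $\rk\mcC[\mfa]$ over the minimal primes $\mfa$ is $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) There exists $c\neq0$ in $A$ with $c\mfa=0$. Then $c\mcH$ is a quotient of $\mcH/\mfa\mcH$. It
is also a non-zero submodule of $\Lambda^\kappa$, so it has positive rank.

(2) By prime avoidance, some $c\in I$ lies in no minimal prime. It suffices to show that
$c\mcC=\mcC$. Indeed $c$ is then injective on $\mcH$, and $\mcH/c\mcH$ has rank $0$.

Suppose that $\mcD=c\mcC$ differs from $\mcC$. Then $\mcD^\vee$ is a proper quotient of
$\Lambda^\kappa$, so $\rk\mcD<\kappa$. By Proposition \ref{propcount}, there exist an odd $m\geq3$
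and $f\in\mcF_m$ such that $\pi_f$ does not occur in $\Pi(\mcD)$. Thus $\Pi(\mcD[\mfp_f])$ is a
proper closed subrepresentation of $\Pi[\mfp_f]$, and it is zero by Lemma \ref{irreducible}.

So $\mcD[\mfp_f]$ is killed by a power of $p$, and the same holds for $\rmm(\mcD)/\mfp_f$. By
Nakayama's lemma, some $c'\notin\mfp_f$ kills $\rmm(\mcD)$, and hence $\mcD$. Therefore $c'c=0$,
and $c$ lies in every minimal prime contained in $\mfp_f$. This is a contradiction.

(3) Every $\mfp_f$ contains a minimal prime. By (2) and Proposition \ref{propcount}, the $f$ for
which it contains two of them have density $0$. We conclude by \eqref{density}.
\end{proof}

\section{\bf The Cohomology of the Diagonal Torus}\label{sectorus}

For a smooth representation $\mcD$ of $T$, let $H^i(\mcD)$, $i=0,1,2$, be the cohomology of the
Koszul complex $\mcD\to\mcD^2\to\mcD$ of the commuting operators $\gamma-1$ and $t-\nu$. Put
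$M^i(\mcD)=H^i(\mcD)^\vee$. The map $u\mapsto(0,u)$ embeds $\mcC^{T_0}/(t-\nu)\mcC^{T_0}$ in
$H^1(\mcC)$. By \eqref{Mdual},
\begin{equation}\label{quotient}
M\text{ is a quotient of }M^1(\mcC).
\end{equation}

\subsection{Irreducible representations}

\begin{lemma}\label{local}
\leavevmode
\begin{enumerate}
\item If $\mcD$ is a representation of $G$ of finite length, the $H^i(\mcD)$ are finite.
\item If $f\in\mcF_m$ with $m\geq3$ odd, then $M^1(\mcC[\mfp_f])[1/p]$ has dimension $2$ over
$L_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\sigma$ be as in (L3). On its dual, the transposed complex is the Koszul complex of
$\gamma^{-1}-1$ and $\psi-\nu$. The projection $\varprojlim_\psi D^\sharp\to D^\sharp$ is
surjective, and $\psi$ is topologically nilpotent on its kernel. Also, $\psi$ is locally nilpotent
on $D/D^\sharp$ modulo every power of $p$ \cite{ColmezMir}. So $\psi-\nu$ is bijective on that
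kernel and on $D/D^\sharp$, and we may replace $\varprojlim_\psi D^\sharp$ by $D$.

The resulting complex is Herr's complex \cite{Herr}. It computes the Galois cohomology of the
twist of $V$ by the unramified character defined by $\nu$. Over $k$ these groups are finite. In
characteristic $0$, the groups $H^0$ and $H^2$ vanish because $V$ is irreducible, so $H^1$ has
dimension $2$ by Tate's formula for the Euler characteristic. With Lemma \ref{irreducible}, this
proves (2).

For (1) we may assume that $\mcD$ is irreducible, and we have just treated the supersingular case.
By \cite{BL} there remain the characters, the principal series and the twists of the Steinberg
representation. The case of characters is clear. The torus $T$ has three orbits on
$\mathbb P^1(\Qp)$. So a parabolically induced representation contains $C_c^\infty(T,k)$ with
codimension $2$. On $C_c^\infty(T,k)$ the operator $\gamma-1$ is surjective, with kernel
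$k[t,t^{-1}]$. On this kernel $t-\nu$ is injective with cokernel $k$. This settles the principal
series, and also the twists of the Steinberg representation, which are quotients of induced
representations by characters.
\end{proof}

\subsection{Finite generation}
Let $\mcD$ be an $A[G]$-subquotient of some $\mcC^n$. Every vector of $\mcD$ lies in one of the
finite $A$-modules $\mcD^{K(r)}[p^r]$. Hence the $M^i(\mcD)$ are compact $A$-modules.

\begin{prop}\label{propfg}
The $A$-modules $M^i(\mcD)$ are finitely generated. In particular $M$ is finitely generated.
\end{prop}

\begin{proof}
Write $\mfm=(c_1,\dots,c_r)$. We treat the $\mcD$ killed by $c_1,\dots,c_j$, by descending
induction on $j$. If $j=r$, then $\rmm(\mcD)$ is finite, so $\mcD$ has finite length and
Lemma \ref{local} applies.

Let $j<r$ and $c=c_{j+1}$. The induction hypothesis applies to $\mcD[c]$ and $\mcD/c\mcD$.
Multiplication by $c$ factors as $H^i(\mcD)\to H^i(c\mcD)\to H^i(\mcD)$. The kernel of the first
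map is a quotient of $H^i(\mcD[c])$. The kernel of the second is a quotient of
$H^{i-1}(\mcD/c\mcD)$. So the dual of $H^i(\mcD)[c]$, which is $M^i(\mcD)/cM^i(\mcD)$, is finitely
generated. The topological Nakayama lemma completes the induction. The last assertion follows from
\eqref{quotient}.
\end{proof}

\subsection{The fibres at supercuspidal points}

\begin{prop}\label{propfibre}
Let $f\in\mcF_m$ with $m\geq3$ odd. Then $M^+\otimes_AL_f$ and $M^-\otimes_AL_f$ both have
dimension $1$ over $L_f$.
\end{prop}

\begin{proof}
Write $\mfp=\mfp_f$. We first show that, for every $\mcD$ as above,
\begin{equation}\label{H0}
M^0(\mcD)_\mfp=0 .
\end{equation}
A smooth vector fixed by $t^2$ is fixed by all $n(x)$ and $\ov n(x)$. So $H^0(\mcD)$ is contained
in $\mcD_0=\mcD^{\SL_2(\Qp)}$. The group $G$ acts on the admissible representation $\mcD_0$ through
a finite quotient, so $\mcD_0^\vee$ is finitely generated over $\mcO$. If $\mfp$ were in its
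support, then $\Pi(\mcD_0[\mfp])$ would be a non-zero representation of finite dimension over
$L_f$ on which $Z$ acts through $x_f$. This contradicts (L2) and Lemma \ref{irreducible}, and
\eqref{H0} follows.

Next let $c_1,\dots,c_n$ generate $\mfp$. They define a map $\mcC\to\mcC^n$ with kernel
$\mcC[\mfp]$. Let $\mcD$ be its image and $\mcD'$ its cokernel. Dualizing the two long exact
sequences gives exact sequences
$$M^1(\mcC)^n\to M^1(\mcD)\to M^0(\mcD'),\qquad M^1(\mcD)\to M^1(\mcC)\to M^1(\mcC[\mfp]).$$
The composite $M^1(\mcC)^n\to M^1(\mcC)$ has image $\mfp M^1(\mcC)$. We localize at $\mfp$ and
apply \eqref{H0} to $\mcD'$. This shows that $M^1(\mcC)\otimes_AL_f$ embeds in
$M^1(\mcC[\mfp])[1/p]$. By Lemma \ref{local} and \eqref{quotient},
\begin{equation}\label{two}
\dim M^+\otimes_AL_f+\dim M^-\otimes_AL_f\leq2 .
\end{equation}

It remains to see that neither term is zero. Let $s$ be a sign, let $\mfa\subset\mfp$ be a minimal
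prime, and put $I=\mfa+\Ann_A(M^s)$. By Proposition \ref{propsurvive} and \eqref{linear}, we have
$\Ann_A(M^s)\subset\mfp_{f'}$ for all $r\geq 3$ and all $f'\in\mcF^s_r$. So
$\mcF_r^s(\mcC[I])=\mcF_r^s(\mcC[\mfa])$. Propositions \ref{propcount} and \ref{propcomp}(1) give
$\rk\mcC[I]\geq1$. By Proposition \ref{propcomp}(2), the ideal $I$ lies in a minimal prime, which
must be $\mfa$. Hence $\Ann_A(M^s)\subset\mfp$. Since $M^s$ is finitely generated, we conclude that
$M^s\otimes_AL_f\neq0$.
\end{proof}

\section{\bf Propagation and Non-vanishing}\label{secend}

\subsection{Proof of Theorem \ref{thmC}}
Let $e^s\in M^s$ be the component of the measure $e$ of Proposition \ref{propmeasure}. By
Proposition \ref{propsurvive}, for $f\in\mcF_m^s$ the number $\lambda_f(e^s)=\lambda_f(e)$ is a
non-zero multiple of $\mcP(f)$.

In particular $\lambda_{f_0}(e^s)\neq0$. By \eqref{linear}, the image of $e^s$ in
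$M^s\otimes_AL_{f_0}$ is non-zero. This space is a line by Proposition \ref{propfibre}. So the
finitely generated module $M^s/Ae^s$ has zero fibre at $\mfp_{f_0}$. By Nakayama's lemma there
exists $c\notin\mfp_{f_0}$ with
$$cM^s\subset Ae^s .$$

Now let $f\in\mcF_m^s$ satisfy $\mcP(f)=0$. Then $\lambda_f$ vanishes on $Ae^s$, so
$x_f(c)\lambda_f$ vanishes on $M^s$. But $\lambda_f$ is non-zero on $M^s$ by Proposition
\ref{propsurvive}. Hence $x_f(c)=0$. \qed

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
Let $s$ be either sign if $g\neq h$, and let $s=+$ if $g=h$. By Proposition \ref{propmoment} there
exist an odd $m_0\geq3$ and $f_0\in\mcF^s_{m_0}$ with $\mcP(f_0)\neq0$. Let $c$ be given by Theorem
\ref{thmC}, and let $\mfa\subset\mfp_{f_0}$ be a minimal prime.

Since $c\notin\mfa$, the ideal $\mfa+cA$ lies in no minimal prime. By Propositions
\ref{propcomp}(2) and \ref{propcount}, only $O(p^{m/2})$ forms $f\in\mcF_m^s$ have
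$\mfa+cA\subset\mfp_f$. Theorem \ref{thmC} and \eqref{HK} therefore give
\begin{equation}\label{final}
|\{f\in\mcF_m^s,\ \mfa\subset\mfp_f,\ L(1/2,g\times h\times f)=0\}|\ll p^{m/2}.
\end{equation}

By Propositions \ref{propcount} and \ref{propcomp}(1), the proportion of $f\in\mcF_m^s$ with
$\mfa\subset\mfp_f$ tends to $\rk\mcC[\mfa]/\kappa\geq1/\kappa$. The set $\mcE_m$ is the union of
the $\mcF_m^s$ over the signs considered. This proves Theorem \ref{thmB}.

If $q=2$ and $p\in\{3,5\}$, then $\kappa=1$ by \eqref{kappa}. By Proposition \ref{propcomp}, the
ring $A$ then has a single minimal prime. So the condition $\mfa\subset\mfp_f$ holds for every
$f$, and \eqref{final} is Theorem \ref{thmA}. \qed

\renewcommand\refname{\bf References}
\end{document}
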